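\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=cyan,linkcolor=blue]{hyperref}

\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ep}{\epsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi*}{Definition}
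\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Classifying Gromov-Thurston manifolds up to homotopy equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In dimension at least four, we show that homotopy equivalent Gromov-Thurston manifolds are isometric, and that none of them is hyperbolic, once the branch loci have collars wider than a constant depending only on the dimension. For an arbitrary branch locus, we show that all but finitely many branching degrees are determined by the homotopy type, and that all of them are in the absence of symmetries.
\end{abstract}

\maketitle

\section{Introduction}

Gromov and Thurston \cite{GT} used branched covers to produce closed manifolds with curvature pinched close to $-1$ and no hyperbolic metric. We describe their construction in the terminology of Sisto and Viaggi \cite{SV}, and attach two numbers to its input.

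\begin{defi*}[GT-Pair, Width, Symmetry Number]
A \emph{GT-pair} $(M,B)$ consists of a closed orientable hyperbolic $d$-manifold $M$ and a connected totally geodesic submanifold $B$ of codimension two that bounds a compact orientable totally geodesic hypersurface $W$, the \emph{wall}. Its \emph{width} is the normal injectivity radius of $B$. Its \emph{symmetry number} $s$ is the order of the group of isometries of $B$ that extend to orientation-preserving isometries of $M$.
\end{defi*}

Cutting $M$ along $W$ and gluing $k$ copies cyclically gives the \emph{GT-manifold} $M_k$. It inherits a hyperbolic cone metric with angle $2\pi k$ along $B$, to which all volumes and isometries of $M_k$ refer.

The main theorem of \cite{SV} provides a constant $I=I(M,B)$ such that $M_k$ and $M_{k'}$ are not homotopy equivalent if $k/\gcd(k,k')$ or $k'/\gcd(k,k')$ exceeds $I$. It gives no information on small degrees, or on infinite families such as $(k,k')=(2j,3j)$. One expects that distinct degrees always give distinct homotopy types. We prove this for pairs of large width, which is the setting of Gromov and Thurston's pinching theorem.

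\begin{corA}\label{A}
For every $d\ge4$ there is $R_d>0$ such that, for every GT-pair of dimension $d$ and width at least $R_d$, no two of the manifolds $M_1=M,M_2,M_3,\dots$ are homotopy equivalent.
\end{corA}

This follows from a classification that also allows the pair to vary.

\begin{thmA}\label{B}
For every $d\ge4$ there is $R_d>0$ with the following property. Let $(M,B)$ and $(M',B')$ be GT-pairs of dimension $d$ and width at least $R_d$, and let $k,k'\ge2$.
\begin{enumerate}
\item $M_k$ is not homotopy equivalent to a closed hyperbolic manifold.
\item If $M_k$ is homotopy equivalent to $M'_{k'}$, then they are isometric. In particular $k=k'$, and the two pairs are isometric.
\end{enumerate}
\end{thmA}

The constant depends neither on the degrees nor on the sizes of $M$ and $B$. Part (1) proves, for these pairs, the conjecture stated by Hamenst\"adt \cite{H} that a nontrivial branched cover in dimension $d\ge4$ is never hyperbolic. Extending joint work with J\"ackel \cite{HJ}, she showed that at most one degree gives a hyperbolic manifold when $B$ bounds in the fixed set of a reflection.

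With no assumption on the width, the symmetry number controls the possible coincidences. Put $k_0=Is$, with $I$ the constant of \cite{SV} (see Theorem \ref{SV}).

\begin{thmA}\label{C}
Let $(M,B)$ be any GT-pair of dimension $d\ge4$.
\begin{enumerate}
\item Fewer than $2s$ of the manifolds $M_k$ have any given homotopy type. In particular, if $s=1$ then no two of them are homotopy equivalent.
\item If $M_k$ and $M_{k'}$ are homotopy equivalent and $k\ne k'$, then $\gcd(k,k')$ divides $s$, and $k,k'\le k_0$.
\end{enumerate}
\end{thmA}

Sisto and Viaggi also prove that $|\Out(\pi_1M_k)|$ divides $J^kk$ for some $J=J(M,B)$. For large $k$ we identify this group.

\begin{thmA}\label{D}
Let $(M,B)$ be any GT-pair of dimension $d\ge4$, and let $k>k_0$. Then $\Isom(M_k)\to\Out(\pi_1M_k)$ is an isomorphism. In particular, $|\Out(\pi_1M_k)|$ divides $k\,|\Isom(M,B)|$.
\end{thmA}

Finally, they show that the homotopy type determines the branch locus when both degrees are large and one of them has only large prime factors. We remove the condition on prime factors.

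\begin{thmA}\label{E}
Let $(M,B)$ and $(M',B')$ be any GT-pairs of dimension $d\ge4$, let $k,k'\ge2$, and suppose that $M_k$ is homotopy equivalent to $M'_{k'}$. Let $s$ and $k_0$ refer to $(M,B)$. Assume that $\gcd(k,k')\nmid s$, or that $k>k_0$ and $k'\nmid s$. Then $\pi_1B\cong\pi_1B'$, so $B$ and $B'$ are isometric if $d\ge5$. If moreover $k=k'$, then $M_k$ and $M'_k$ are isometric.
\end{thmA}

Only the assertions involving $k_0$ depend on the counting theorem of \cite{SV}.

\subsection*{Earlier methods and what remains open}
For a fixed pair, the Euler characteristic separates all degrees in even dimensions \cite{SV}, and hyperbolic volume does so in dimension three (Remark \ref{dim3}; compare Salgueiro \cite{Sa}). We do not prove the expected statement for every pair. What remains are the pairs of odd dimension $d\ge5$ with width less than $R_d$ and $s\ge2$. For each of these, only the finitely many degrees allowed by Theorem \ref{C}(2) are undecided. Our proof gives no explicit value for $R_d$.

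\subsection*{Overview and outline}
Section \ref{sec:geom} fixes notation and smooths the cone metric in two ways.

Section \ref{sec:axes} studies the limit sets of branch loci. As in \cite{SV}, we place the deck groups of two branched coverings in one finite group of outer automorphisms. For knots, this point of view appears in Reni and Zimmermann \cite{RZ}. Smith theory and the classical counting of trivially intersecting subgroups then give criteria for an isomorphism to match the branch loci.

Section \ref{sec:vol} proves two versions of the inequality of Besson, Courtois and Gallot \cite{BCG1,BCG2} in which the Ricci curvature enters only through an integral. We use them, together with the model Einstein metrics of Fine and Premoselli \cite{FP}, to compare cone angles. Theorems \ref{C}, \ref{D} and \ref{E} follow in Section \ref{sec:out}.

Section \ref{sec:wide} proves Theorem \ref{B}. The total defect in the volume inequality is $O(k\vol B)$, which is negligible compared with the volume of a wide tube around $B$. So the natural map is almost isometric on most of the tube; see \cite{BBCG} for an earlier use of almost-equality in this inequality. Liouville's theorem then forces the tube to surround a branch locus of the target.

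\section{Geometry of the branched cover}\label{sec:geom}

From now on $d\ge4$. The letter $c$ and the constants in $O(\cdot)$ are positive and depend only on $d$, unless stated otherwise.

\subsection{Notation}
Let $N=M_k$ with $k\ge2$, and let $\Gamma=\pi_1N$. The universal cover $X$ is ${\rm CAT}(-1)$. Fix a lift $\tilde B\cong\HH^{d-2}$ of $B$, with limit set $\Lambda\subset\partial X$. Let $P\cong\pi_1B$ be its stabiliser in $\Gamma$, which is also the stabiliser of $\Lambda$.

The lifts of the deck transformations of $N\to M$ form a group $Q=\Gamma\rtimes C$, where $C$ is the group of order $k$ of rotations about $\tilde B$. The stabiliser of $\tilde B$ in $Q$ is $P\times C$. A finite subgroup of $Q$ fixes a point of $X$, so it is $\Gamma$-conjugate into $C$. If $K$ is the normal closure of $C$ in $Q$, then
\[
X/K=\HH^d,\qquad Q/K=\pi_1M.
\]
We write $D:X\to\HH^d$ for the projection. The corresponding objects for $N'=M'_{k'}$ carry primes.

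The wall gives a parallel framing of the normal bundle of $B$. Hence on a tube around $B$ the cone metric is
\begin{equation}\label{tube}
dt^2+\sigma(t)^2d\vartheta^2+\cosh^2t\;g_B,\qquad\vartheta\in\RR/2\pi\ZZ,
\end{equation}
with $\sigma=k\sinh t$. For a general $\sigma$, the curvature operator of \eqref{tube} is diagonal in the coordinate frame, with eigenvalues $-\sigma''/\sigma$, $-\sigma'\tanh t/\sigma$ and $-1$.

A convex $\sigma$ equal to $\sinh t$ near $0$ and to $k\sinh t$ outside a small interval gives a smooth negatively curved metric in which $B$ is totally geodesic \cite{GT}. Therefore
\[
\partial X\cong S^{d-1},\qquad\Lambda\cong S^{d-3},\qquad\partial X-\Lambda\cong\tilde B\times S^1.
\]

\begin{rem}
Pairs of arbitrarily large width exist in every dimension. Take a closed non-orientable arithmetic $(d-2)$-manifold of simplest type \cite{LR}. By separability of geometrically finite subgroups \cite{BHW}, it embeds, one-sidedly and with an arbitrarily wide collar, in an orientable arithmetic $(d-1)$-manifold. Cutting along it gives a wall $W$ with connected boundary. Separability again embeds a wide neighbourhood of $W$ in a closed orientable hyperbolic $d$-manifold.
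\end{rem}

\subsection{Two smoothings}
Put $p=d/2$. For a smooth metric let $\mathcal R=-\Ric/(d-1)$, and let $\lambda(x)$ be the maximum of $1$ and the eigenvalues of $\mathcal R$ at $x$.

\begin{lemma}\label{smooth}
Suppose that the width exceeds $1$. Then $N$ has smooth metrics of the following two kinds, each equal to the cone metric for $t\ge1$ and outside the tube.
\begin{enumerate}
\item A metric with $\int_N\lambda^p\le\vol N+O(k\vol B)$.
\item For any $\kappa<1$, a metric with sectional curvature at most $-\kappa^2$ and volume arbitrarily close to $\vol N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth $\eta:[0,\infty)\to[0,1]$ that vanishes on $[0,1/2]$ and equals $1$ on $[1,\infty)$.

For (1), take $\sigma=a\sinh t$ with $a=1+(k-1)\eta^d$. Then $\lambda=O(1+k\eta^{d-2}/a)$ and $k\eta^d\le a\le k$. Since $(k\eta^{d-2})^p(k\eta^d)^{1-p}=k$, we get $\lambda^pa=O(k)$. Integrate over $t\le1$.

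For (2), take the maximum of $\sinh t$ and $k\sinh(t-\delta(1-\eta(t)))$. As $\delta\to0$, each function satisfies $\sigma''\ge(1-o(1))\sigma$ and $\sigma'\tanh t\ge(1-o(1))\sigma$ where it realises the maximum. Rounding off the convex corner preserves these inequalities up to an arbitrarily small error.
\end{proof}

\section{Axes and finite groups}\label{sec:axes}

The group $\Out(\Gamma)$ is finite, because $\Gamma$ is hyperbolic and does not split over a cyclic group \cite{Pa,BF}. It follows that $\Gamma$ has finite index in both $\Aut(\Gamma)$ and $\Aut(Q)$. These groups act faithfully on $\partial X$, and we regard them as groups of homeomorphisms. In either group the pointwise stabiliser of $\Lambda$ is finite, since it meets $\Gamma$ trivially. The same holds for the centraliser of a non-elementary subgroup of $\Gamma$.

\subsection{Isomorphisms that preserve the branch locus}
We use Smith theory in the following form \cite{Bo,Br}. Let $f$ have prime order $l$.
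\begin{itemize}
\item If $f$ is an orientation-preserving homeomorphism of a sphere, its fixed set is a mod $l$ cohomology sphere and cohomology manifold of positive even codimension.
\item If $f$ acts cellularly on a contractible finite-dimensional complex, its fixed set is nonempty and connected.
\end{itemize}

\begin{lemma}\label{cyclic}
A finite group of orientation-preserving homeomorphisms of $\partial X$ that fix $\Lambda$ pointwise acts freely on $\partial X-\Lambda$ and is cyclic.
\end{lemma}

\begin{proof}
The fixed set of an element of prime order has dimension at most $d-3$ and contains $\Lambda\cong S^{d-3}$. So it is a connected cohomology manifold of dimension $d-3$, and it equals $\Lambda$ by invariance of domain. This proves freeness. The quotient of $\partial X-\Lambda\cong\tilde B\times S^1$ is an aspherical manifold. Its fundamental group is torsion-free and virtually $\ZZ$, hence is $\ZZ$. Our group is a quotient of it.
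\end{proof}

\begin{pro}\label{isom}
If $k=k'$, then every isomorphism $\phi:\Gamma\to\Gamma'$ with $\phi(P)=P'$ is induced by an isometry $X\to X'$.
\end{pro}

\begin{proof}
Identify $\partial X$ with $\partial X'$ by $\phi$. Then $C$ and $C'$ are subgroups of the same order in a finite group as in Lemma \ref{cyclic}, so they coincide. Thus $\phi$ extends to $Q\to Q'$ and descends to $\pi_1M\to\pi_1M'$.

By Mostow rigidity the last map is induced by an isometry of $\HH^d$. It takes $D\tilde B$ to $D'\tilde B'$, so it induces an isometry of pairs. It therefore lifts to an isometry $h:X\to X'$ of orbifold universal covers, with $h\tilde B=\tilde B'$ and $hQh^{-1}=Q'$.

Let $\psi=h^{-1}\circ\phi\in\Aut(Q)$. We must show that $\psi\in C$. It preserves $\Lambda$ and induces the identity on $Q/K$. Hence $\psi(g)\in gC$ for $g\in P$, and $\psi$ fixes $\Lambda$ pointwise. It acts trivially on $H_d(Q;\mathbb Q)=H_d(M;\mathbb Q)$, so it preserves the orientation of $\partial X$. By Lemma \ref{cyclic}, $\langle C,\psi\rangle$ is cyclic.

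Suppose that $\psi\notin C$. Choose $\hat C\le\langle C,\psi\rangle$ containing $C$ with prime index $l$. Put $\hat Q=Q\hat C$ and $\hat K=K\hat C$. Then $\hat K$ is normal in $\hat Q$, and $\hat K/K\cong\ZZ/l$.

We claim that a finite subgroup $L\le\hat K$ meeting $\hat C$ nontrivially lies in $\hat C$. This is clear if $L\cap K=1$, as then $|L|=l$. Otherwise $L$ preserves the fixed set of $L\cap K$, which is $g\Lambda$ for some $g\in\Gamma$. The stabiliser of $g\Lambda$ in $\hat K$ is $g\hat Cg^{-1}$. Nontrivial elements of this group have fixed set exactly $g\Lambda$, so $g\Lambda=\Lambda$. The claim follows.

Let $\mathcal X$ be a finite-dimensional classifying space for proper actions of the hyperbolic group $\hat Q$, for instance a subdivided Rips complex \cite{MS}. Both $\mathcal X$ and $X$ are classifying spaces for proper actions of $K$, so $\mathcal X/K\simeq\HH^d$ is contractible. Let $\Phi\subset\mathcal X$ be the subcomplex of points whose stabiliser in $\hat K$ is not contained in $K$. Then $\Phi/K$ is the fixed set of $\hat K/K$, so it is connected.

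For a lift $g\tilde B$, consider the points of $\Phi$ whose stabiliser lies in $g\hat Cg^{-1}$. This set is nonempty. By the claim it is a union of components of $\Phi$, since incident cells have nested stabilisers. Different lifts give disjoint sets. Hence $K$ is transitive on the lifts of $B$ to $X$. This is absurd, because $B$ has more than one lift to $\HH^d$.
\end{proof}

An isometry $N\to N'$ preserves the branch locus and its cone angle. So it forces $k=k'$, conjugates the deck groups, and descends to an isometry of pairs.

\subsection{Counting axes}
Let $A\le\Aut(\Gamma)$ be the subgroup preserving the orientation of $\partial X$, and let $G=A/\Gamma$. Let $Z\le A$ be the pointwise stabiliser of $\Lambda$. It is cyclic, contains $C$, centralises $P$, and embeds in $G$. By Proposition \ref{isom}, it acts on $X$ by rotations about $\tilde B$.

The group $G$ acts transitively on $\Omega=\Gamma\backslash(A\cdot\Lambda)$. By Proposition \ref{isom}, the stabiliser $G_0$ of $[\Lambda]$ is $\Isom^+(N)$. Restricting isometries to $B$ shows that $Z$ is normal in $G_0$ and that
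\begin{equation}\label{index}
[G_0:Z]\ \text{ divides }\ s.
\end{equation}

\begin{dfn}[Aligned Structures]
A \emph{GT-structure} on $\Gamma$ is an identification $\Gamma=\pi_1(M'_{k'})$ with $k'\ge2$. It determines an \emph{axis} $\Lambda'\subset\partial X$ and groups $P'$ and $C'\le Z'\le A$. It is \emph{aligned} with the original structure if $\Lambda'\in A\cdot\Lambda$. In that case we can change the identification so that $P=P'$.
\end{dfn}

\begin{pro}\label{count}
The following hold.
\begin{enumerate}
\item $|\Omega|\equiv1$ modulo $k/\gcd(k,s)$.
\item If a structure of degree $k'$ is not aligned with the original one, then $k'/\gcd(k',s)$ divides $|\Omega|$, and $\gcd(k,k')$ divides $s$.
\item Pairwise non-aligned structures with degrees $k_i$ and symmetry numbers $s_i$ satisfy $\sum_i(1-1/k_i)/s_i<1$.
\end{enumerate}
\end{pro}

\begin{proof}
We begin with an observation.
\begin{itemize}
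\item[$(*)$] If $a\in A$ and the images of $C'$ and $aZa^{-1}$ in $G$ meet nontrivially, then $a\Lambda\in\Gamma\cdot\Lambda'$.
\end{itemize}
Indeed, some nontrivial element of $aZa^{-1}$ then lies in $\Gamma C'=Q'$. It has finite order, so it is $\Gamma$-conjugate into $C'$. By Lemma \ref{cyclic}, its fixed set is both $a\Lambda$ and a $\Gamma$-translate of $\Lambda'$.

By $(*)$ and \eqref{index}, the stabiliser in $C'$ of a point of $\Omega$ other than $[\Lambda']$ has order dividing $s$. So its orbit has size divisible by $k'/\gcd(k',s)$. Taking $C'=C$ gives (1). In the non-aligned case $[\Lambda']\notin\Omega$, which gives the first part of (2). Consequently $k/\gcd(k,s)$ and $k'/\gcd(k',s)$ are coprime. Checking one prime at a time, this means that $\gcd(k,k')\mid s$.

For (3), let $Z^*$ be the set of elements of $Z$ having a nontrivial power in $C$. Its complement in $Z$ is the subgroup of elements of order prime to $k$, which has index at least $k$. By $(*)$, the sets $gZ^*g^{-1}$ for $g\in G/G_0$ are disjoint. They therefore cover a proportion at least $(1-1/k)/s$ of $G$. By $(*)$ again, the sets coming from non-aligned structures are disjoint. None contains the identity.
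\end{proof}

Call a group of isometries of $\HH^{d-2}$ \emph{irreducible} if it preserves no nonempty proper totally geodesic subspace.

\begin{lemma}\label{common}
If $P\cap P'$ acts irreducibly on both $\tilde B$ and $\tilde B'$, then the two structures are aligned.
\end{lemma}

\begin{proof}
The group $H=P\cap P'$ is non-elementary, so its centraliser $L$ in $A$ is finite. It contains $Z$ and $Z'$. An element of $L$ preserving $\Lambda$ acts on $\tilde B$ as an isometry of finite order. Its fixed set is a nonempty $H$-invariant totally geodesic subspace, so it is all of $\tilde B$. Thus the stabiliser of $\Lambda$ in $L$ is $Z$.

By Lemma \ref{cyclic}, the groups $gZg^{-1}$ for $g\in L/Z$ intersect pairwise trivially. Together they contain $|L|(1-1/|Z|)\ge|L|/2$ nontrivial elements. The same holds for $Z'$. So a conjugate of $Z$ and a conjugate of $Z'$ share a nontrivial element, and hence have the same axis.
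\end{proof}

\section{Volume inequalities}\label{sec:vol}

\subsection{The natural map}
Let $(Y,g)$ and $(Y',g')$ be closed oriented Riemannian $d$-manifolds, where $g'$ has sectional curvature at most $-\kappa^2$ with $0<\kappa\le1$. Let $f:Y\to Y'$ have degree one and induce an isomorphism on $\pi_1$.

The cover $\tilde Y$ is Gromov hyperbolic, with bounded geometry and positive bottom of the spectrum. By Ancona's theorem \cite{An}, its Martin boundary is its Gromov boundary. In particular, the harmonic measures $\nu_x$ form an equivariant family of atomless probability measures on $\partial\tilde Y$, and
\[
d\nu_x(\xi)=e^{\ell_\xi(x)}\,d\nu_o(\xi)
\]
with each $e^{\ell_\xi}$ harmonic. Write $\av{\cdot}$ for the average over $\xi$ with respect to $\nu_x$, and put
\[
v=\nabla\ell_\xi/(d-1),\qquad q=|v|^2,\qquad\mathsf S=\av{v\otimes v}.
\]
The next lemma integrates the Bochner inequality of Li and Wang \cite{LiW} against harmonic measure. Ledrappier and Wang \cite{LeW} use a closely related device.

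\begin{lemma}\label{bochner}
$\int_Y\av{q^p}\le\int_Y\av{q^{p-2}\mathcal R(v,v)}$.
\end{lemma}

\begin{proof}
We have $\Delta\ell=-|\nabla\ell|^2$. In an orthonormal frame whose first vector is parallel to $\nabla\ell$,
\[
|\Hess\ell|^2\ge\frac{(\Delta\ell-\ell_{11})^2}{d-1}\ge\frac{|\nabla\ell|^4+\nabla\ell\cdot\nabla|\nabla\ell|^2}{d-1}.
\]
So Bochner's formula gives
\begin{equation}\label{boch}
\tfrac12\Delta q+\tfrac{d-2}{d-1}\nabla\ell\cdot\nabla q\ge(d-1)\big(q^2-\mathcal R(v,v)\big).
\end{equation}
If $\Psi$ is a smooth function of $q$, the vector fields $\av{\Psi\nabla\ell}$ and $\av{\nabla\Psi}$ descend to $Y$. Their divergences are $\av{\nabla\ell\cdot\nabla\Psi}$ and $\av{\Delta\Psi+\nabla\ell\cdot\nabla\Psi}$. Hence
\[
\int_Y\av{\nabla\ell\cdot\nabla\Psi}=\int_Y\av{\Delta\Psi}=0.
\]
Take $\Psi=(q+\ep)^{p-1}$, which is convex in $q$ because $p\ge2$. It follows that the left side of \eqref{boch}, multiplied by $(q+\ep)^{p-2}$, has non-positive integral. Let $\ep\to0$.
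\end{proof}

We recall the construction of \cite{BCG1,BCG2}. Let $\beta_\xi$ be the Busemann function of $\partial f(\xi)$ on $\tilde Y'$, and let $F(x)$ be the minimum point of $\av{\beta_\xi}$. This defines a $C^1$ map $F:Y\to Y'$ homotopic to $f$. Put $w=\nabla\beta_\xi(F(x))$ and $\mathsf H=\av{w\otimes w}$. Differentiating $\av w=0$ gives
\begin{equation}\label{dF}
\av{\Hess\beta_\xi}\circ dF=-(d-1)\av{w\otimes v},\qquad\text{where }\av{\Hess\beta_\xi}\ge\kappa(\mathrm{Id}-\mathsf H).
\end{equation}
By \cite{BCG1}, the function $(\det\mathsf H)^{1/2}/\det(\mathrm{Id}-\mathsf H)$ on positive matrices of trace one is at most $(\sqrt d/(d-1))^d$, and it approaches this value only as $\mathsf H\to\mathrm{Id}/d$. The Cauchy--Schwarz, arithmetic-geometric mean and Jensen inequalities now give
\begin{equation}\label{chain}
\kappa^d|\Jac F|\le(d-1)^d\frac{(\det\mathsf H\det\mathsf S)^{1/2}}{\det(\mathrm{Id}-\mathsf H)}\le\det(d\,\mathsf S)^{1/2}\le\av q^p\le\av{q^p}.
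\end{equation}
Let
\[
y_\lambda(q)=\lambda^p+(p-1)q^p-p\lambda q^{p-1}.
\]
This is non-negative by Young's inequality, and $y_1(q)\ge c(q-1)^2$.

\begin{pro}\label{ineq1}
The \emph{defect} $e=\av{q^p+y_\lambda(q)}-\kappa^d\Jac F$ is non-negative, and
\[
\kappa^d\vol Y'+\int_Ye\le\int_Y\lambda^p.
\]
\end{pro}

\begin{proof}
The first claim follows from \eqref{chain}. Lemma \ref{bochner} gives $p\int\av{q^p}\le\int\av{p\lambda q^{p-1}}$, which says that $\int\av{q^p+y_\lambda(q)}\le\int\lambda^p$. Finally, $\int\Jac F=\vol Y'$.
\end{proof}

\begin{pro}\label{ineq2}
Suppose that $\kappa=1$ and that $\mathcal E=\mathcal R-g$ satisfies $|\mathcal E|\le1$. Then
\[
\vol Y'\le\vol Y+\frac12\int_Y\tr\mathcal E+O\Big(\int_Y|\mathcal E|^2\Big).
\]
\end{pro}

\begin{proof}
Yau's gradient estimate gives $q=O(1)$. Put $e'=\av{q^p+y_1(q)}-\det(d\,\mathsf S)^{1/2}$. The arithmetic-geometric mean inequality is strict to second order, so
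\[
e'\ge c\big(\av{(q-1)^2}+|d\,\mathsf S-\mathrm{Id}|^2\big).
\]
Therefore
\[
p\av{q^{p-2}\mathcal E(v,v)}=\tfrac12\tr\mathcal E+O(|\mathcal E|\sqrt{e'})\le\tfrac12\tr\mathcal E+e'+O(|\mathcal E|^2).
\]
Lemma \ref{bochner} can be rewritten as
\[
\int\av{q^p+y_1(q)}\le\vol Y+p\int\av{q^{p-2}\mathcal E(v,v)}.
\]
By \eqref{chain}, the left side is at least $\vol Y'+\int e'$. Cancel $\int e'$.
\end{proof}

\subsection{Comparing cone angles}

\begin{lemma}\label{cone}
Let $Y$ be a closed oriented hyperbolic cone manifold with angle $\theta$ along $B$. Suppose that $B$ has a tube of radius $R$ of the form \eqref{tube}, with $\sigma=\frac{\theta}{2\pi}\sinh t$. Let $Y\to M'$ be a degree one map to a closed hyperbolic manifold that is an isomorphism on $\pi_1$.
\begin{enumerate}
\item If $\theta\le2\pi$, then $\vol M'\le\vol Y$.
\item If $\theta\ne2\pi$ lies in a compact set $J\subset(0,\infty)$, and $R$ is large in terms of $d$ and $J$, then
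\[
\vol M'<\vol Y+\frac{\theta-2\pi}{d-1}\vol B.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\theta<2\pi$, minimising geodesics between regular points of $\tilde Y$ avoid the singular set. So in all cases the volume entropy of $Y$ is at most $d-1$. Increasing $\sigma$ to $\sinh t$ near $t=0$ gives a larger smooth metric of almost the same volume, whose entropy $h$ is no larger. Now apply the inequality $h^d\vol\ge(d-1)^d\vol M'$ of \cite{BCG1}.

(2) Constants may now depend on $J$. Put $U=\cosh R$. Following \cite{FP}, replace the metric on the tube by
\[
\frac{du^2}{V}+V\,d\alpha^2+u^2g_B,\qquad V=u^2-1+\varphi,\qquad\varphi=m\,\chi(u/U)\,u^{3-d},
\]
where $\alpha\in\RR/\theta\ZZ$ and $u_0\le u<U$. Here $\chi$ is a fixed cutoff, equal to $1$ on $[0,1/3]$ and to $0$ on $[1/2,\infty)$. The numbers $u_0>0$ and $m$ are defined by
\[
(d-1)u_0-\frac{d-3}{u_0}=\frac{4\pi}{\theta},\qquad m=u_0^{d-3}-u_0^{d-1}.
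\]
Then $V(u_0)=0$, $V'(u_0)=4\pi/\theta$, and $V>0$ for $u>u_0$ when $R$ is large. So the metric closes up smoothly. For $u\ge U/2$ it is the original metric, with $u=\cosh t$. Note that $u_0\ne1$ and $m=O(|u_0-1|)$.

The curvature operator has eigenvalues $-V''/2$, $-V'/2u$ and $-(1+V)/u^2$, and the volume form is $u^{d-2}\,du\,d\alpha\,d\vol_B$. It follows that $\mathcal E=0$ outside $U/3\le u\le U/2$, that $|\mathcal E|=O(|m|U^{1-d})$ there, and that
\[
\tr\mathcal E=\frac{u^{2-d}(u^{d-2}\varphi)''}{d-1}.
\]
Hence
\[
\int\tr\mathcal E=-\frac{m\,\theta\vol B}{d-1},\qquad\int|\mathcal E|^2=O(m^2U^{1-d}\vol B).
\]
The volume has changed by $\theta(1-u_0^{d-1})\vol B/(d-1)$. Proposition \ref{ineq2} therefore gives
\[
\vol M'\le\vol Y+\frac{\theta\vol B}{d-1}\Big(1-\frac{u_0^{d-1}+u_0^{d-3}}2+O(m^2U^{1-d})\Big).
\]
Finally,
\[
\frac{u_0^{d-1}+u_0^{d-3}}2-\frac{2\pi}\theta=\frac{u_0^d+u_0^{d-2}+(d-3)-(d-1)u_0^2}{2u_0}\ge c(u_0-1)^2.
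\]
Indeed, the numerator is positive for $u_0\ne1$ by the arithmetic-geometric mean inequality, and its second derivative at $1$ is $2(d-2)^2$. For large $U$ this gain exceeds the error term.
\end{proof}

\begin{cor}\label{degrees}
Suppose that $N=M_k$ and $N'=M'_{k'}$ give aligned structures on $\Gamma$. Then $k=k'$ in each of the following cases.
\begin{enumerate}
\item $(M,B)=(M',B')$.
\item $1/a\le k/k'\le a$, and both widths are large in terms of $d$ and $a$.
\end{enumerate}
\end{cor}

\begin{proof}
We may assume that $P=P'$. Then $C'\le Z$ acts on $X$ by rotations about $\tilde B$. All finite subgroups of $Q'=\Gamma C'$ are conjugate into $C'$. So $Y=X/Q'=N/C'$ is a cone manifold with angle $2\pi k/k'$ along $B$, with the same width as $(M,B)$, and with volume $\vol N/k'$.

Its fundamental group is the quotient of $Q'$ by the elements having fixed points, namely $Q'/K'=\pi_1M'$. The resulting map $Y\to M'$ has degree $\pm1$, because $N\to Y$ has degree $k'$ and the composition $N\to M'$ has degree $\pm k'$. Thus Lemma \ref{cone} applies. It also applies with the two structures exchanged.

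In case (1), if $k<k'$ we get $\vol M\le\frac k{k'}\vol M$, which is false.

In case (2), $P=P'$ implies $\vol B=\vol B'$, by Mostow rigidity or Gauss--Bonnet. If $k\ne k'$ we get
\[
\vol N'<\vol N+\frac{2\pi(k-k')}{d-1}\vol B,\qquad\vol N<\vol N'+\frac{2\pi(k'-k)}{d-1}\vol B.
\]
Adding these gives a contradiction.
\end{proof}

\begin{rem}\label{dim3}
Lemma \ref{cone}(1) also holds for $d=3$, with the same proof. By geometrisation, $M_{k'}$ then has a hyperbolic metric invariant under the deck group. For $k<k'$ this induces a cone metric on $M_k$ with angle $2\pi k/k'$. So the hyperbolic volume of $M_k$ is at most $k/k'$ times that of $M_{k'}$.
\end{rem}

\section{Outer automorphism groups}\label{sec:out}

We now prove Theorems \ref{C}, \ref{D} and \ref{E}. The constant $k_0=Is$ comes from the following result.

\begin{thm}[Sisto--Viaggi \cite{SV}]\label{SV}
For each GT-pair there is $I$ such that, for all $k\ge2$, the number of conjugacy classes of injections $\pi_1(M-W)\to\pi_1M_k$ is $jk$ with $1\le j\le I$. Consequently, if $M_k$ and $M_{k'}$ are homotopy equivalent, then $k/\gcd(k,k')\le I$.
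\end{thm}

\begin{proof}[Proof of Theorem \ref{C}]
For $k\ge2$ the map $M_k\to M$ has degree $k$, so $M_k$ has larger simplicial volume than $M_1$. We may thus assume that all degrees are at least $2$. By Corollary \ref{degrees}(1), structures that come from $(M,B)$ and have distinct degrees are not aligned. Part (1) follows from Proposition \ref{count}(3), where each term is at least $1/2s$. For (2), Proposition \ref{count}(2) gives $\gcd(k,k')\mid s$, and then Theorem \ref{SV} gives $k,k'\le Is$.
\end{proof}

\begin{lemma}\label{one}
If $k>k_0$, then $|\Omega|=1$.
\end{lemma}

\begin{proof}
One copy of $M-W$ in $M_k$ gives an injection $\pi_1(M-W)\to\Gamma$ whose image $S$ contains $P$ properly \cite{SV}. An element of $A$ that is the identity on $S$ fixes the limit set of $S$ pointwise. This limit set contains $\Lambda$ properly, so the element is trivial by Lemma \ref{cyclic}. Hence $G$ acts freely on the orbit of the class of this injection, and $|G|\le Ik$.

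Since $|G_0|\ge k$, we get $|\Omega|\le I<k/\gcd(k,s)$. Now apply Proposition \ref{count}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
An automorphism $a$ of $\Gamma$ defines a second structure of degree $k$, with axis $a\Lambda$. Since $k\nmid s$, it is aligned with the first by Proposition \ref{count}(2). By Lemma \ref{one}, $a\Lambda\in\Gamma\cdot\Lambda$. So $a$ is induced by an isometry, by Proposition \ref{isom}.

For injectivity, an isometry of $X$ commuting with $\Gamma$ has bounded displacement, so it is trivial. The bound on the order holds because isometries descend to $(M,B)$, with kernel the deck group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{E}]
Under either hypothesis the structures are aligned, by Proposition \ref{count}(2) and Lemma \ref{one}. So $P\cong P'$. The remaining claims follow from Mostow rigidity and Proposition \ref{isom}.
\end{proof}

\section{Wide branch loci}\label{sec:wide}

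We prove Theorem \ref{B} by contradiction. Suppose that there are homotopy equivalences $N_n\to N'_n$ between non-isometric spaces, each of which is either a hyperbolic manifold or a GT-manifold of degree at least $2$ and width at least $R_n$, where $R_n\to\infty$. A hyperbolic manifold is given degree $1$ and empty branch locus. We usually omit $n$, and we orient the manifolds so that the equivalences have degree one.

\subsection{The defect is small}
Put $\mu=k\vol B$ and $\mu'=k'\vol B'$. Exchanging the manifolds if necessary, assume that $\mu\ge\mu'$. By Mostow rigidity, $\mu>0$. Pass to a subsequence along which $\mu'/\mu$ converges. Choose $r_n\ge3$ so that the $r_n$-neighbourhood $T$ of $B'$ has volume $O(\mu)$, and so that $r_n\to\infty$ if $\mu'/\mu\to0$.

Applying Proposition \ref{ineq1} and Lemma \ref{smooth} to the inverse equivalence gives $\vol N\le\vol N'+O(\mu)$.

Now give $N$ the first metric of Lemma \ref{smooth}. Give $N'$ the second, chosen so that $\kappa=\kappa_n\to1$ and so that its volume, with or without the factor $\kappa^d$, is within $\mu$ of the cone volume. Let $F=F_n$ denote both the natural map and its lift $X\to X'$. Proposition \ref{ineq1} and \eqref{chain} give
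\[
\int_Ne=O(\mu),\qquad\int_N(|\Jac F|-\Jac F)=O(\mu).
\]
By the area formula, the second integral equals $\int_{N'}(\#F^{-1}(y)-1)\,dy$.

Let $\mathcal M$ be the set of $x\in N$ such that $F(x)\in T$ or $F(x)$ has more than one preimage. It follows that the measure
\[
\mathfrak m=(e+1_{\mathcal M}|\Jac F|)\,d\vol
\]
has total mass $O(\mu)$. We lift $\mathcal M$ and $\mathfrak m$ to $X$. Since $F$ is an isomorphism on $\pi_1$, two distinct points of $X$ with the same image in $X'$ both lie in $\mathcal M$.

\begin{lemma}\label{reg}
Let $L\ge1$, let $x\in X$ be at distance at least $L+3$ from the singular set, and suppose that $\mathfrak m(B(x,L+1))\le\delta$.
\begin{enumerate}
\item If $\delta\le\delta_0(d)$ and $n$ is large, then on $B(x,L)$ the map $F$ is $O(1)$-Lipschitz and stays at distance at least $r_n-1$ from the singular set of $X'$. Moreover, no unit ball in $B(x,L)$ is contained in $\mathcal M$.
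\item Given $L$ and $\ep>0$, if $\delta$ is small enough and $n$ is large, then $D'\circ F$ is $\ep$-close on $B(x,L)$ to an isometric embedding into $\HH^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $B(x,L+1)$ we have $\lambda=1$, and $v=O(1)$ by the Harnack inequality. Consider a point where $e$ is small. There $\av{(q-1)^2}$ is small, so every term of \eqref{chain} is close to $1$. Hence $\mathsf H$ and $\mathsf S$ are close to $\mathrm{Id}/d$. By \eqref{dF}, $\|dF\|$ is at most slightly larger than $1$. As $\Jac F$ is close to $1$, the differential $dF$ is close to an orientation-preserving isometry.

Call such a point \emph{good} if it is not in $\mathcal M$. Good points fill all of $B(x,L+1)$ except for a set of volume $O(\delta)$.

Let $x_0$ be good, so that $\mathsf H(x_0)\le\mathrm{Id}/3$. Move away from $x_0$ for as long as $\mathsf H\le\mathrm{Id}/2$ and $F$ stays within distance $1$ of $F(x_0)$. The first condition and \eqref{dF} give $\|dF\|=O(1)$. By the second, the unit ball around the image point is hyperbolic. Comparison with the distance from a point on the boundary of this ball gives $0\le\Hess\beta_\xi\le\coth1$. Differentiating $\mathsf H=\av{w\otimes w}$ then gives $|\nabla\mathsf H|=O(1)$. So both conditions persist on a ball of radius $c$ about $x_0$. For small $\delta$ these balls cover $B(x,L)$, which proves (1).

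For (2), take a sequence with $\delta\to0$ and $\kappa\to1$. After normalising by isometries, the maps $D'\circ F$ subconverge uniformly to a Lipschitz map $f$. Their differentials approach orientation-preserving isometries in measure. Lower semicontinuity gives $\|df\|\le1$, and weak continuity of Jacobians gives $\Jac f=1$. So $df$ is an orientation-preserving isometry almost everywhere. By Reshetnyak's form of Liouville's theorem \cite{Re}, $f$ is an isometric embedding.
\end{proof}

\subsection{The limit of a tube}
Let $\mathcal B=\HH^{d-2}\times\RR$. The model tube is $\mathcal B\times(0,\infty)$ with the metric
\[
dt^2+\sinh^2t\,d\alpha^2+\cosh^2t\;g_{\HH^{d-2}}.
\]
It is the universal cover of $\HH^d-\HH^{d-2}$. At infinity the covering map extends to the universal covering $\pi:\mathcal B\to S^{d-1}-\partial\HH^{d-2}$. The region $1<t<R_n$ covers the corresponding shell around $\tilde B$ in $X$, by reducing $\alpha$ modulo $2\pi k$. We pull back $F$ and $\mathfrak m$ to it.

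For $z\in\mathcal B$ put
\[
E(z)=\int_{\mathcal B\times(3,R_n)}\exp\big(-d\cdot\dist(z,z')\big)\,d\mathfrak m(z',t).
\]
This descends to $B\times\RR/2\pi k\ZZ$, which has volume $2\pi\mu$. The kernel is integrable on $\mathcal B$, so the average of $E$ is $O(1)$.

\begin{dfn}[Matched Point]
A point $z=(b,\alpha)$ is \emph{$(t,\ep)$-matched} if there are a lift $\Sigma\subset X'$ of $B'$ and an isometry $\iota:\tilde B\to\Sigma$ with the following property. For every $b'\in B(b,2)$, the point $F(b',\alpha,t)$ is at distance less than $R_n$ from $\Sigma$, and its projection to $\Sigma$ is within $\ep$ of $\iota(b')$.
\end{dfn}

\begin{lemma}\label{limit}
Let $z_n$ be points, defined along some subsequence, with $E(z_n)$ bounded. Then $\lim\mu'/\mu>0$. Moreover, along a further subsequence, for every $\ep>0$ and every sufficiently large $t$, the point $z_n$ is $(t,\ep)$-matched for all large $n$.
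\end{lemma}

\begin{proof}
Move $z_n$ to a fixed point $(b_0,0)$ by an isometry of the model. The measures $\mathfrak m$ subconverge to a measure that is finite on $\mathcal K\times(3,\infty)$ for every bounded $\mathcal K\subset\mathcal B$. So balls of fixed radius whose centres go to infinity over $\mathcal K$ have limiting mass tending to zero.

Exhaust $\mathcal B$ by bounded connected open sets $\mathcal K_j$, and let $\mathcal U=\bigcup_j\mathcal K_j\times(t_j,\infty)$ with each $t_j$ large. Lemma \ref{reg}(1) then applies on each compact subset of $\mathcal U$ for large $n$. After composing with isometries of $\HH^d$, the maps $D'\circ F_n$ subconverge locally uniformly to a map $f:\mathcal U\to\HH^d$. By Lemma \ref{reg}(2), on balls of any fixed radius whose centres go to infinity over a bounded set, $f$ is asymptotic to isometric embeddings.

\emph{Step 1: the boundary map.}
Let $\xi\in\mathcal B$, and let $\mathcal H\subset\mathcal U$ be a sufficiently small hyperbolic half-space with $\xi$ in the interior of its boundary at infinity. By the local-to-global principle for quasi-geodesics, $f|_{\mathcal H}$ is a quasi-isometric embedding. So $f$ extends continuously to a locally injective map $h:\mathcal B\to S^{d-1}$.

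Recentre $f$ by isometries along a ray converging to $\xi$. The resulting maps are uniform quasi-isometric embeddings converging to an isometry, so their boundary maps converge locally uniformly to a M\"obius map. Hence $h$ has linear dilatation $1$ at every $\xi$. Since $d-1\ge3$, Gehring's form of Liouville's theorem \cite{Ge} shows that $h$ is locally M\"obius. As $\mathcal B$ is connected, we may normalise so that $h=\pi$.

Choose a half-space neighbourhood $\mathcal V\subset\HH^d$ of $\pi(\xi)$ that misses the image of the hyperplane bounding $\mathcal H$. The proper map $f|_{\mathcal H}$ has constant degree over $\mathcal V$. This degree is $\pm1$, because $f|_{\mathcal H}$ is a quasi-isometric embedding that is close to an isometry on large balls near $\xi$. In particular, $\mathcal V\subset f(\mathcal H)$.

\emph{Step 2: the target is singular nearby.}
The lifts of $B'$ to $\HH^d$ are at mutual distance at least $2R_n$. So after our normalisation and a further subsequence, they either leave every compact set or converge to a single plane $\Pi$ of codimension two.

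Suppose that they leave every compact set. Take small half-spaces $\mathcal H_1$ and $\mathcal H_2$ at $(b_0,0)$ and $(b_0,2\pi)$. They have disjoint images in $X$, because $k\ge2$. But their centres at infinity have the same image under $\pi$. So there is a closed unit ball $O\subset\mathcal H_1$ such that $f(O)$ lies in the set $\mathcal V$ belonging to $\mathcal H_2$.

By stability of the degree, there is a compact set $O'\subset\mathcal H_2$ with $D'F_n(O)\subset D'F_n(O')$ for all large $n$. Join $O$ and $O'$ inside a compact connected subset of $\mathcal U$. For large $n$, the image of this subset under $F_n$ lies in a ball of $X'$ that misses the singular set, and $D'$ is injective on this ball. Hence $F_n(O)\subset F_n(O')$, and so $O\subset\mathcal M$. This contradicts Lemma \ref{reg}(1). Thus $\Pi$ exists.

\emph{Step 3: the axes agree.}
By Lemma \ref{reg}(1), the maps $D'\circ F_n$ stay at distance at least $r_n-1$ from the lifts of $B'$. Since $\Pi$ exists, $r_n$ does not tend to infinity, so $\lim\mu'/\mu>0$.

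Also, $f(\mathcal U)$ misses $\Pi$. By Step 1, $\partial\Pi$ then misses $\pi(\mathcal B)$, so $\Pi=\HH^{d-2}$. As $t\to\infty$, the point $f(b',0,t)$ converges to $\pi(b',0)$, uniformly for $b'\in B(b_0,2)$. Its projection to $\Pi$ therefore converges to $b'$. Fixing a large $t$ and letting $n\to\infty$ shows that $z_n$ is $(t,\ep)$-matched.
\end{proof}

\begin{lemma}\label{most}
For every $\ep>0$ there is $t$ such that, for infinitely many $n$, a proportion at least $1-\ep$ of $B\times\RR/2\pi k\ZZ$ is $(t,\ep)$-matched.
\end{lemma}

\begin{proof}
Suppose not. Choose $E_0$ so that $E\le E_0$ outside a set of proportion $\ep/2$. To a point $z$ associate a sequence $\omega_n(z)$ of zeros and ones, indexed by the integers $t\ge4$. Its $t$-th entry is $1$ when $t<R_n$, $E(z)\le E_0$, and $z$ is not $(t,\ep)$-matched.

For uniformly random $z$, the laws of $\omega_n(z)$ subconverge to a law under which each entry is $1$ with probability at least $\ep/2$. By Fatou's lemma, its support contains a sequence $\omega$ with infinitely many ones. So along a subsequence there are points $z_n$ with $\omega_n(z_n)\to\omega$. These points contradict Lemma \ref{limit}.
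\end{proof}

\subsection{A common subgroup}
We identify $\Gamma$ with $\Gamma'$.

\begin{lemma}\label{irr}
For infinitely many $n$ there is a lift $\Sigma\subset X'$ of $B'$ whose stabiliser in $P$ acts irreducibly on both $\tilde B$ and $\Sigma$.
\end{lemma}

\begin{proof}
There is $c_0=c_0(d)>0$ such that, for every nonempty proper totally geodesic subspace $\Theta\subset\HH^{d-2}$ and every $b$, the average of $\dist(\cdot,\Theta)$ over $B(b,1)$ is at least $\dist(b,\Theta)+c_0$. Indeed, normalise these functions to vanish at $b$. Together with the Busemann functions they form a compact family of convex functions on $B(b,1)$. None of them is harmonic, since $d-2\ge2$.

Choose $\ep>0$ with $(c_0-2\ep)(1-\ep)>(1+2\ep)\ep$, and take $t$ and $n$ from Lemma \ref{most}. For some $\alpha$, the $P$-invariant set
\[
\mathcal G=\{b\in\tilde B:(b,\alpha)\text{ is $(t,\ep)$-matched}\}
\]
has proportion at least $1-\ep$ in $B$. Split it into sets $\mathcal G_\Sigma$ according to the lift in the definition of matching. Their open $2$-neighbourhoods are disjoint, because the open $R_n$-tubes around the lifts are disjoint.

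Suppose that the stabiliser in $P$ of each $\Sigma$ preserves a nonempty proper totally geodesic subspace $\Theta_\Sigma$ of $\tilde B$ or of $\Sigma$. Choose these subspaces $P$-equivariantly. For $b$ in the $2$-neighbourhood of $\mathcal G_\Sigma$, define $\tau(b)$ as follows. In the first case it is the distance from $b$ to $\Theta_\Sigma$. In the second case it is the distance to $\Theta_\Sigma$ from the projection of $F(b,\alpha,t)$ to $\Sigma$.

The function $\tau$ is $P$-invariant. On each ball $B(b,2)$ with $b\in\mathcal G$, it is within $\ep$ of the distance from a proper totally geodesic subspace. Hence, for $b\in\mathcal G$, the difference $\tau(b')-\tau(b)$ has average at least $c_0-2\ep$ over $b'\in B(b,1)$, and is at most $1+2\ep$ there.

Integrate this average over $b\in\mathcal G/P$. The result is at least $(c_0-2\ep)(1-\ep)\vol B$. On the other hand, the pairs with $b'\in\mathcal G$ contribute zero by antisymmetry, and the remaining pairs contribute at most $(1+2\ep)\ep\vol B$. This contradicts the choice of $\ep$.
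\end{proof}

\subsection{Assembling the proof of Theorem \ref{B}}
Since $E$ has bounded average, Lemma \ref{limit} gives $\lim\mu'/\mu>0$. So for large $n$ the branch locus $B'$ is nonempty, and $N'$ is a GT-manifold of degree at least $2$.

By Lemmas \ref{irr} and \ref{common}, the two structures are aligned for infinitely many $n$. For these $n$ we have $\vol B=\vol B'$, so $k'/k=\mu'/\mu$ is bounded away from $0$ and $\infty$. Since $R_n\to\infty$, Corollary \ref{degrees}(2) gives $k=k'$ when $n$ is large. By Proposition \ref{isom}, $N$ and $N'$ are then isometric, contrary to our assumption. This proves Theorem \ref{B}, and with it Corollary \ref{A}. \qed

\begin{thebibliography}{BBCG}

\bibitem[An]{An} A. Ancona, \emph{Th\'eorie du potentiel sur les graphes et les vari\'et\'es}, Lecture Notes in Math. 1427, Springer, 1990.

\bibitem[BHW]{BHW} N. Bergeron, F. Haglund and D. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. 83 (2011).

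\bibitem[BBCG]{BBCG} L. Bessi\`eres, G. Besson, G. Courtois and S. Gallot, \emph{Differentiable rigidity under Ricci curvature lower bound}, Duke Math. J. 161 (2012).

\bibitem[BCG1]{BCG1} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).

\bibitem[BCG2]{BCG2} G. Besson, G. Courtois and S. Gallot, \emph{Minimal entropy and Mostow's rigidity theorems}, Ergodic Theory Dynam. Systems 16 (1996).

\bibitem[BF]{BF} M. Bestvina and M. Feighn, \emph{Stable actions of groups on real trees}, Invent. Math. 121 (1995).

\bibitem[Bo]{Bo} A. Borel, \emph{Seminar on transformation groups}, Ann. of Math. Studies 46, Princeton, 1960.

\bibitem[Br]{Br} G. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[FP]{FP} J. Fine and B. Premoselli, \emph{Examples of compact Einstein four-manifolds with negative curvature}, J. Amer. Math. Soc. 33 (2020).

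\bibitem[Ge]{Ge} F. Gehring, \emph{Rings and quasiconformal mappings in space}, Trans. Amer. Math. Soc. 103 (1962).

\bibitem[GT]{GT} M. Gromov and W. Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. 89 (1987).

\bibitem[H]{H} U. Hamenst\"adt, \emph{The geometry of branched coverings of hyperbolic manifolds}, arXiv:2605.01027.

\bibitem[HJ]{HJ} U. Hamenst\"adt and F. J\"ackel, \emph{Negatively curved Einstein metrics on Gromov-Thurston manifolds}, arXiv:2411.12956.

\bibitem[LeW]{LeW} F. Ledrappier and X. Wang, \emph{An integral formula for the volume entropy with applications to rigidity}, J. Differential Geom. 85 (2010).

\bibitem[LiW]{LiW} P. Li and J. Wang, \emph{Complete manifolds with positive spectrum, II}, J. Differential Geom. 62 (2002).

\bibitem[LR]{LR} D. Long and A. Reid, \emph{Constructing hyperbolic manifolds which bound geometrically}, Math. Res. Lett. 8 (2001).

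\bibitem[MS]{MS} D. Meintrup and T. Schick, \emph{A model for the universal space for proper actions of a hyperbolic group}, New York J. Math. 8 (2002).

\bibitem[Pa]{Pa} F. Paulin, \emph{Outer automorphisms of hyperbolic groups and small actions on $\RR$-trees}, in Arboreal group theory, Springer, 1991.

\bibitem[RZ]{RZ} M. Reni and B. Zimmermann, \emph{Hyperbolic 3-manifolds as cyclic branched coverings}, Comment. Math. Helv. 76 (2001).

\bibitem[Re]{Re} Yu. Reshetnyak, \emph{Liouville's conformal mapping theorem under minimal regularity hypotheses}, Siberian Math. J. 8 (1967).

\bibitem[Sa]{Sa} A. Salgueiro, \emph{On the degrees of branched coverings over links}, C. R. Acad. Sci. Paris 336 (2003).

\bibitem[SV]{SV} A. Sisto and G. Viaggi, \emph{Distinguishing Gromov-Thurston manifolds using algebraic Dehn fillings}, arXiv:2606.27074.

\end{thebibliography}

\end{document}
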